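\documentclass{amsart}

\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\E}{\operatorname{E}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\Alt}{\operatorname{Alt}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\fix}{\operatorname{fix}}
\newcommand{\cS}{\mathcal{S}}

\title{Generating the Symmetric Group and Counting Primitive Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $P_2(n)$ be the probability that two random permutations of degree $n$ lie in a common primitive group not containing $A_n$. Babai (1989) deduced from the Classification of Finite Simple Groups that $P_2(n)\leq n^{\sqrt n}/n!$. Without the Classification, Eberhard and Virchow (2019) obtained $P_2(n)\leq n^{-2+o(1)}$, and Eberhard (2024) bounded the probability of generating such a group by $\exp(-c\sqrt{n\log n})$. We prove without the Classification that $P_2(n)\leq \exp(n^{2/3}(\log n)^C)/n!$. The proof rests on the Odd Order Theorem and on a new way of counting simple groups, which uses random simply connected complexes.
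\end{abstract}

\maketitle

\section{Introduction}

For $G\in\{A_n,S_n\}$ let $p(G)$ be the probability that two independent uniformly random elements $\pi,\sigma\in G$ generate a group containing $A_n$. The pairs which generate an intransitive or imprimitive group can be treated by direct counting. The group-theoretic difficulty in estimating $p(G)$ lies in the quantity
\[
 P_2(n):=\frac{\#\{(\pi,\sigma)\in S_n^2:\ \pi,\sigma\in H\text{ for some primitive }H\not\geq A_n\}}{n!^2}.
\]

J. D. Dixon \cite{Di69} proved that $p(S_n)\to1$, as Netto had conjectured, and J. Bovey \cite{Bo} showed that $P_2(n)\leq n^{-1+o(1)}$. By means of the Classification of Finite Simple Groups (CFSG), L. Babai \cite{Ba89} obtained
\begin{equation}\label{babai}
 P_2(n)\leq n^{\sqrt n}/n!
\end{equation}
for large $n$. From this Dixon \cite{Di05} derived the asymptotic series
\[
 p(G)\sim1-\frac1n-\frac1{n^2}-\frac4{n^3}-\frac{23}{n^4}-\cdots.
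\]

Much less has been proved without CFSG. S. Eberhard and S.-C. Virchow \cite{EV} showed that
\[
 P_2(n)\leq n^{-2+o(1)},\qquad\text{whence}\qquad p(G)=1-\frac1n+\O(n^{-2+\epsilon}).
\]
Later Eberhard \cite{Eb} proved that the probability that $\langle\pi,\sigma\rangle$ is primitive and does not contain $A_n$ is at most
\[
 \exp\bigl(-c\sqrt{n\log n}\bigr),
\]
which is enough for Dixon's series. Here we prove a bound of the same shape as \eqref{babai}. \textit{We use the Odd Order Theorem of W. Feit and J. G. Thompson \cite{FT}, so the proof is not elementary, but no result of this paper depends on CFSG.} Throughout, $c$ and $C$ denote positive absolute constants.

\begin{thm}\label{main}
For all sufficiently large $n$ we have
\[
 P_2(n)\leq\frac{\exp\bigl(n^{2/3}(\log n)^C\bigr)}{n!}.
\]
\end{thm}

Let $q(G)$ be the probability that two random elements of $G$ generate a primitive group. Since $0\leq q(G)-p(G)\leq4P_2(n)$, we obtain the following.

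\begin{thm}\label{generation}
For $G=A_n$ and for $G=S_n$ we have
\[
 p(G)=q(G)+\O\left(\frac{\exp\bigl(n^{2/3}(\log n)^C\bigr)}{n!}\right).
\]
\end{thm}

If $n$ is prime, for instance, then $q(S_n)=a_n/(n\cdot n!)$, where $a_n$ is given by M. Hall's recurrence $a_n=n\cdot n!-\sum_{k=1}^{n-1}(n-k)!\,a_k$ (see \cite{Ha}).

The exponent $2/3$ in Theorem~\ref{main} cannot be replaced by any number below $1/2$ (see Section~\ref{two}). By \eqref{babai} the correct exponent is $1/2$, and we have not been able to reach this without CFSG.

Good CFSG-free bounds for the order of a primitive group have long been available. What Theorem~\ref{main} requires is a bound for the number of these groups.

\begin{thm}\label{count}
For all sufficiently large $n$, both of the following are at most $\exp(n^{2/3}(\log n)^C)$:
\begin{enumerate}
\item[(a)] the number $s(n)$ of isomorphism types of simple subgroups of $S_n$;
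\item[(b)] the number of conjugacy classes of primitive subgroups of $S_n$.
\end{enumerate}
\end{thm}

With CFSG, L. Pyber and A. Shalev \cite{PS} bound the number in (b) by $n^{\O(\log n)}$. Part (a) also improves the CFSG-free bound $\exp(N^{2/3+o(1)})$ of P. X. Gallagher \cite{Ga} for the number of groups of order $N$.

\begin{cor}\label{order-N}
For all sufficiently large $N$ there are at most $\exp(N^{4/9}(\log N)^C)$ isomorphism types of groups of order $N$.
\end{cor}

The plan of the proof is as follows. Let $G$ be a nonabelian simple group and let $H$ be a proper subgroup of least index $n$. We first show that $\log|G|$ is bounded by a power of $\log n$ unless $G$ is alternating. By induction we may regard $H$ as known, and we then describe $G$ with about $n^{2/3}$ further bits. This is not hard if some element $x\neq1$ has many fixed points on $G/H$, or if some two-point stabilizer is large. In the remaining case we choose $\O(\log n)$ random subsets of $G/H$ of size about $n^{1/3}$. The triangles inside their translates, together with a few more orbits of triangles, form a simply connected complex, and this gives a presentation of $G$. The saving arises because a set of size $k$ costs about $k^2$ relations but supplies about $k^3$ triangles.

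Several ideas are borrowed. Counting groups by induction on a large subgroup goes back to Gallagher \cite{Ga}, and the reduction to composition factors to P. M. Neumann \cite{Ne}. Presentations arising from simply connected complexes are classical (see \cite{Br84}). Proving simple connectivity by connecting the intersection of two vertex links is the method of E. Babson, C. Hoffman and M. Kahle \cite[Section 2]{BHK}, who treat complexes with independent triangles.

\section{Some group theory}

This section collects the known results that we need. Groups act on the left. We write $G_{uv}$, $G_{uvw}$ and $G_{(I)}$ for pointwise stabilizers, and $\fix(x)$ for the number of fixed points of $x$. The notation $X\ll Y$ means $X=\O(Y)$, and all implied constants are absolute. We put
\[
 \ell:=\lceil\log_2n\rceil.
\]

\begin{lem}\label{BF}
Let $G$ be a nonabelian finite simple group and let $H$ be a proper subgroup of least index $n$. Then $|H|\geq\sqrt n$.
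\end{lem}
\begin{proof}
By \cite{FT} the order of $G$ is even. R. Brauer and K. A. Fowler \cite{BF} proved that a group of even order $N>2$ has a proper subgroup of order at least $N^{1/3}$. Hence $|H|^3\geq n|H|$.
\end{proof}

\begin{lem}\label{classical}
Let $m$ be sufficiently large and let $U\leq S_m$ be a primitive group not containing $A_m$. Then
\begin{enumerate}
\item[(a)] $|S_m:U|\geq\lfloor(m+1)/2\rfloor!$;
\item[(b)] if $U$ is $t$-transitive, then $t\ll(\log m)^2/\log\log m$;
\item[(c)] $\log|U|\ll\sqrt m(\log m)^2$.
\end{enumerate}
\end{lem}
\begin{proof}
Part (a) is Bochert's theorem \cite[Theorem 3.3B]{DM}. For (b) see \cite{BS}, and for (c) see \cite{Ba81,Ba82}.
\end{proof}

\begin{lem}\label{small-index}
Let $r$ be an integer with $1\leq r\leq m/100$, and let $U\leq S_m$ have index less than $2^r$. Then $U$ has an orbit $\Delta$ such that $|\Delta|>m-r$ and $U\geq\Alt(\Delta)$.
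\end{lem}
\begin{proof}
The index of $U\cap A_m$ in $A_m$ is less than both $\binom mr$ and $\frac12\binom m{\lfloor m/2\rfloor}$. By \cite[Theorem 5.2A]{DM} the conclusion holds for $U\cap A_m$. This group is normal in $U$, so $U$ preserves $\Delta$.
\end{proof}

\begin{lem}\label{product}
Let $\Gamma_1,\dots,\Gamma_k$ be pairwise non-isomorphic $Q$-sets of size at least $7$, on each of which the group $Q$ induces at least the alternating group. Then the image of $Q$ in $\prod_i\Sym(\Gamma_i)$ contains $\prod_i\Alt(\Gamma_i)$.
\end{lem}
\begin{proof}
The image of $[Q,Q]$ is a subdirect product of the simple groups $\Alt(\Gamma_i)$. If it is not the full product, then its projection to some two factors is the graph of an isomorphism. This isomorphism is induced by a unique bijection $\Gamma_i\to\Gamma_j$. Since $[Q,Q]$ is normal in $Q$, uniqueness makes the bijection $Q$-equivariant, a contradiction.
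\end{proof}

\begin{lem}\label{sections}
Every composition factor of a subgroup of $S_n$ embeds in $S_n$.
\end{lem}
\begin{proof}
Let $U\leq S_n$, let $U/V$ be simple, and let $U_i$ be the pointwise stabilizer of $\{1,\dots,i\}$ in $U$. For the least $i$ with $U_iV\neq U$, the proper subgroup $U_iV/V$ of $U/V$ has index at most $|U_{i-1}:U_i|\leq n$.
\end{proof}

A \emph{partial automorphism} of $H$ is an isomorphism between two subgroups of $H$. If $H\leq G$, then each $g\in G$ induces the partial automorphism
\[
 \phi_g:H\cap g^{-1}Hg\to gHg^{-1}\cap H,\qquad y\mapsto gyg^{-1}.
\]

\begin{lem}\label{extensions}
Let $L$ be a positive integer.
\begin{enumerate}
\item[(a)] A group of order at most $2^L$ is generated by $L$ elements. It has at most $2^{L^2}$ subgroups, at most $2^{L^2}$ automorphisms, and at most $2^{2L^2}$ partial automorphisms.
\item[(b)] Up to isomorphism, at most $2^{2L^4}$ groups of order at most $2^L$ have a given sequence of composition factors.
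\end{enumerate}
\end{lem}
\begin{proof}
A chain of subgroups has length at most $L$, and a homomorphism is determined by the images of generators. This gives (a).

For (b) it suffices to show that there are at most $2^{2L^3}$ extensions with given kernel $A$ and given quotient $T$, where $|A|,|T|\leq2^L$. By (a) there are at most $2^{L^3}$ homomorphisms $T\to\Out(A)$. Each belongs to at most $|H^2(T,Z)|$ extensions, where $Z$ is the centre of $A$ (see \cite[IV.6]{Br82}). Restriction embeds $H^2(T,Z)$ in the product of the groups $H^2(P,Z)$, with one Sylow subgroup $P$ for each prime (see \cite[III.10]{Br82}). If $|P|=p^a$, then $P$ has a power-commutator presentation with at most $a^2$ relators. An extension of the module $Z$ by $P$ is determined by the values of the relators on lifts of the generators, so $|H^2(P,Z)|\leq|Z|^{a^2}$. The exponents $a$ sum to at most $L$, and therefore $|H^2(T,Z)|\leq2^{L^3}$.
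\end{proof}

\section{The order of a simple group}

Our count loses powers of $\log|G|$, so neither Lemma~\ref{classical}(c) nor its refinement by X. Sun and J. Wilmes \cite{SW} is strong enough. We need the following auxiliary bound. (With CFSG a sharper one follows from \cite{Ca}.)

\begin{prop}\label{order}
If $G\leq S_n$ is simple and not isomorphic to an alternating group, then $\log|G|\ll(\log n)^9$.
\end{prop}

The proof consists of two lemmas. The first begins with a random separation argument in the manner of \cite{Ba81,Ba82}. The halving procedure in the second is in the spirit of Babai's Split-or-Johnson routine \cite{Ba16}.

\begin{lem}\label{split}
Let $G$ be a nonabelian simple group acting transitively on a set $\Omega$ of size $n$. If all orbits of $K\leq G$ have size at most $n/2$, then $|G|\leq|G:K|^{\O(\ell^2)}$.
\end{lem}
\begin{proof}
Some union $B$ of $K$-orbits satisfies $n/4\leq|B|\leq3n/4$. Let $D(\alpha,\beta)$ be the probability that $gB$ separates $\alpha$ from $\beta$, for random $g\in G$. By a union bound there are $k\ll\ell$ translates of $B$ such that every pair with $D(\alpha,\beta)\geq1/10$ is separated by one of them. Let $Q$ be the intersection of the corresponding conjugates of $K$. Then $|G:Q|\leq|G:K|^k$, and $D(\alpha,x\alpha)<1/10$ for all $x\in Q$ and $\alpha\in\Omega$.

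Give $\mathbb C^\Omega$ the inner product defined by the uniform probability measure, and let $\Pi=\E_{x\in Q}x$ be the orthogonal projection onto the $Q$-invariant vectors. The function $f=\1_B-|B|/n$ satisfies $\|f\|^2\geq3/16$, and
\[
 \|f\|^2-\E_{g\in G}\|\Pi gf\|^2=\tfrac12\E_{g\in G}\E_{x\in Q}\|gf-xgf\|^2\leq\tfrac1{20}\leq\tfrac12\|f\|^2.
\]
Decompose the orthogonal complement of the constants into mutually orthogonal irreducible submodules $V$. All of these are nontrivial, hence faithful. Put $\Pi_g=g^{-1}\Pi g$. By Schur's lemma $\E_g\Pi_g$ acts on each $V$ as a scalar. By the last display we can fix $V$ for which this scalar is at least $1/2$.

Let $W$ be a subspace of $V$ with orthonormal basis $(w_i)$. The sum $\sum_i\|\Pi_gw_i\|^2$ is at most the rank of $\Pi_g|_W$, and its mean is at least $\frac12\dim W$. Hence $\dim(W\cap\ker\Pi_g)\leq\frac12\dim W$ for some $g$. Since $\dim V<2^\ell$, we find $g_1,\dots,g_\ell$ such that $V\cap\bigcap_i\ker\Pi_{g_i}=0$, so the spaces $\Pi_{g_i}V$ span $V$. The group $\bigcap_ig_i^{-1}Qg_i$ therefore acts trivially on $V$, and so it is trivial. Thus $|G|\leq|G:Q|^\ell$.
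\end{proof}

\begin{lem}\label{giant}
Let $n$ be sufficiently large. Let $G$ be a nonabelian simple group which acts transitively on a set $\Omega$ of size $n$ and has no proper subgroup of index less than $n$. Suppose that every $K\leq G$ of index at most $2^{\ell^7}$ has an orbit $\Omega(K)$ of size greater than $n/2$. Then $G=\Alt(\Omega)$.
\end{lem}
\begin{proof}
\textit{Step 1: a subgroup with a large alternating action.}
If $J\leq K$ and $|G:J|\leq2^{\ell^7}$, then $\Omega(J)\subseteq\Omega(K)$. If this inclusion is strict, we call $(K,J)$ a \emph{cut} of \emph{width} $|K:J|$. For example, $(G,G_\alpha)$ is a cut of width $n$.

Put $R=n^{\ell^2}$. Let $i\geq0$ be maximal such that there is a cut $(K,J)$ with $|G:K|\leq R^i$ and width $m\leq n/2^i$, and fix such a cut. As $m\geq2$ we have $i+1\leq\ell$, so $R^{i+1}\leq2^{\ell^4}$. By maximality,
\begin{equation}\label{width}
 \text{every cut $(K',J')$ with $|G:K'|\leq R^{i+1}$ has width greater than $m/2$.}
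\end{equation}

Consider any cut $(K',J')$ of width at most $m$ with $|G:J'|\leq R^{i+1}$. A subgroup strictly between $J'$ and $K'$ would give a cut violating \eqref{width}, so $K'$ is primitive on $K'/J'$. The relation $\Omega(K'_\delta)=\Omega(K'_{\delta'})$ is an invariant equivalence relation on $K'/J'$. It is not universal, because $\Omega(J')$ is not $K'$-invariant. Hence for $\delta\neq\delta'$ the sets $\Omega(K'_\delta)$ and $\Omega(K'_{\delta'})$ are distinct. They have the same size and both contain $\Omega(K'_{\delta\delta'})$, so $(K'_\delta,K'_{\delta\delta'})$ is again a cut. By \eqref{width} every orbit of $K'_\delta$ on $(K'/J')\setminus\{\delta\}$ has size greater than $m/2$. Thus $K'$ is $2$-transitive on $K'/J'$.

Starting from $(K,J)$ we can apply this argument $\ell^2$ times in succession, since $R^in^{\ell^2}=R^{i+1}$. It follows that $K$ is $\ell^2$-transitive on $K/J$. As $\ell^2\leq m\leq n$, Lemma~\ref{classical}(b) shows that $K$ induces at least $A_m$ on $K/J$.

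Let $K_0$ be the kernel of this action. If $|G:K_0|\leq2^{\ell^7}$, then $\Omega(K_0)$ is a $K$-invariant subset of $\Omega(J)$, which is impossible. Hence $2^{\ell^4}m!>2^{\ell^7}$, and so $m\geq\ell^6/2$.

\textit{Step 2: comparison of the conjugate actions.}
For $x\in G/K$ let $G_x$ be its stabilizer and let $\Delta_x$ be the fibre of $G/J\to G/K$ over $x$. Call $Q\leq G$ \emph{large} if $|G:Q|\leq2^{2\ell^5}$. An intersection of at most $\ell+1$ groups $G_x$ is large. By Lemma~\ref{small-index} with $r=2\ell^5+2$, a large subgroup $Q\leq G_x$ has an orbit $\Delta_x(Q)\subseteq\Delta_x$ of size at least $0.99m$, on which it induces at least the alternating group.

Let $Q'\leq Q\leq G_{xy}$ be large. An isomorphism of $Q$-sets $\Delta_x(Q)\to\Delta_y(Q)$ is unique if it exists, and it restricts to an isomorphism of $Q'$-sets $\Delta_x(Q')\to\Delta_y(Q')$. Suppose instead that there is none. Then the image of $Q$ contains $\Alt(\Delta_x(Q))\times1$ by Lemma~\ref{product}, and the image of $Q'$ meets this group in a subgroup of index at most $2^{2\ell^5}$. By Lemma~\ref{small-index} that subgroup moves a point of $\Delta_x(Q')$, while it fixes $\Delta_y(Q')$ pointwise. So $\Delta_x(Q')\not\cong\Delta_y(Q')$.

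We may therefore write $x\approx y$ if $\Delta_x(Q)\cong\Delta_y(Q)$ for one, and hence every, large $Q\leq G_{xy}$. By passing to triple intersections we see that this is a $G$-invariant equivalence relation on $G/K$. We claim that it has at most $\ell$ classes.

Suppose that $X$ is a set of $\ell+1$ pairwise inequivalent points, and let $Q=\bigcap_{x\in X}G_x$. For $x\in X$ and $\omega\in\Omega(G_x)$ put
\[
 F_x(\omega)=\{\delta\in\Delta_x:\ \omega\notin\Omega(G_\delta)\}.
\]
The map $F_x$ is $G_x$-equivariant, so $f=|F_x(\omega)|$ does not depend on $\omega$. For uniformly random $\omega\in\Omega(G_x)$, each $\delta\in\Delta_x$ lies in $F_x(\omega)$ with probability
\[
 f/m=1-|\Omega(J)|/|\Omega(K)|\in(0,1/2).
\]
The mean size of $F_x(\omega)\setminus\Delta_x(Q)$ is at most $f/100$, so $F_x(\omega)$ misses $\Delta_x(Q)$ with probability at most $1/100$. Hence $F_x(\omega)\cap\Delta_x(Q)$ is nonempty for some $\omega\in\Omega(Q)$, and by transitivity for all $\omega\in\Omega(Q)$. It is a proper subset of $\Delta_x(Q)$ because $f<m/2$. By Lemma~\ref{product}, the $Q$-equivariant map
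\[
 \omega\mapsto\bigl(F_x(\omega)\cap\Delta_x(Q)\bigr)_{x\in X}
\]
takes at least $2^{\ell+1}>n$ values on $\Omega(Q)$. This contradiction proves the claim. Since $G$ permutes the classes transitively and $\ell<n$, there is only one class.

\textit{Step 3: an action of $G$ on about $m$ points.}
For $x,y\in G/K$ let $\psi_{xy}:\Delta_x(G_{xy})\to\Delta_y(G_{xy})$ be the unique isomorphism. Join $\delta$ to $\psi_{xy}(\delta)$ whenever the latter is defined. This gives a $G$-invariant graph on $G/J$ with a loop at each vertex, in which each vertex has at most $I:=|G:K|$ neighbours.

By uniqueness, $\psi_{yz}\psi_{xy}(\delta)=\psi_{xz}(\delta)$ for all $\delta\in\Delta_x(G_{xyz})$. Summing over $z$, we find that $\delta$ and $\psi_{xy}(\delta)$ have at least $0.99I$ common neighbours on average over $\delta\in\Delta_x(G_{xy})$. By transitivity the same holds for every such $\delta$. It follows that vertices at distance $j\geq1$ have at least $(1-j/100)I$ common neighbours. In particular no two vertices are at distance $3$, and any two vertices of a component have at least $0.98I$ common neighbours. At most $I^2$ walks of length $2$ start at a given vertex, so every component has between $0.99I$ and $I/0.98$ vertices.

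Thus $G$ acts transitively on the components, whose number lies between $0.98m$ and $m/0.99$. By hypothesis $n\leq m/0.99$. Hence
\[
 |\Sym(\Omega):G|\leq2\,n!/m!\leq2n^{n/100}.
\]
Since $G$ is primitive on $\Omega$, Lemma~\ref{classical}(a) gives $G=\Alt(\Omega)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{order}]
We may assume that $G$ is nonabelian, that $n$ is the least index of a proper subgroup, and that $n$ is large. By Lemma~\ref{giant} some subgroup of index at most $2^{\ell^7}$ has no orbit of size greater than $n/2$. Now apply Lemma~\ref{split}.
\end{proof}

\section{A simply connected complex}

Let $G\leq\Sym(\Omega)$ be transitive of degree $n$. For a family $\cS$ of subsets of $\Omega$, let $\Sigma(\cS)$ be the simplicial $2$-complex whose $1$-skeleton is the complete graph on $\Omega$, and whose triangles are the $3$-subsets of the sets $gS$ with $g\in G$ and $S\in\cS$. In this section we assume that $n$ is sufficiently large and that
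\begin{enumerate}
\item[(i)] $|G|\geq n^{3/2}$;
\item[(ii)] $\fix(x)\leq n^{2/3}$ for all $x\in G\setminus\{1\}$;
\item[(iii)] $|G_{uv}|\leq n^{1/3}/100$ for all distinct $u,v\in\Omega$.
\end{enumerate}

\begin{prop}\label{complex}
There is a family $\cS$ with $\sum_{S\in\cS}|S|^2\ll n^{2/3}\log n$ such that $\Sigma(\cS)$ is simply connected.
\end{prop}

By (ii) and the orbit-counting lemma, the number of orbits of any $K\leq G$ is at most
\begin{equation}\label{orbits}
 n/|K|+n^{2/3}.
\end{equation}
Together with (i) this shows that the rank of $G$, that is, the number of orbits of a point stabilizer, is at most $2n^{2/3}$.

Let $u\neq v$. Call a point $a\notin\{u,v\}$ \emph{admissible} for $(u,v)$ if $G_{uva}=1$ and both orbits $G_ua$ and $G_va$ have size at least $n^{1/3}/200$. By (ii) and (iii) the first condition fails for at most $n/100$ points. By the bound on the rank, so does each orbit condition. Hence at least $0.95n$ points are admissible.

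Put $\eta=n^{-2/3}$. Let $X_1,\dots,X_6$ be independent random subsets of $\Omega$, each containing every point independently with probability $\eta$, and let $S=X_1\cup\dots\cup X_6$.

\begin{lem}\label{moment}
Let $a$ be admissible for $(u,v)$, and let $B\subseteq\Omega$ with $|B|\geq n/5$. With probability at least $c$ there is a point $b\in B$ such that each of $\{u,a,b\}$ and $\{v,a,b\}$ lies in a $G$-translate of $S$.
\end{lem}
\begin{proof}
Let $W$ be the number of triples $(g,g',b)\in G\times G\times B$ with
\[
 (gu,ga,gb,g'v,g'a,g'b)\in X_1\times\dots\times X_6.
\]
By the Cauchy--Schwarz inequality it suffices to prove that $\E W^2\ll(\E W)^2$.

The ratio $\E W^2/(\E W)^2$ is the mean of $\eta^{-j}$, where $j$ is the number of coordinates in which the sextuples of two independent uniform triples $(g_1,g_1',b_1)$ and $(g_2,g_2',b_2)$ agree. With $x=g_2^{-1}g_1$ and $y=(g_2')^{-1}g_1'$, the six agreements are the events
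\[
 xu=u,\quad xa=a,\quad xb_1=b_2,\quad yv=v,\quad ya=a,\quad yb_1=b_2.
\]
Bound $\eta^{-j}$ by the product of $1+\eta^{-1}\1_{\mathcal E}$ over these events $\mathcal E$, and expand the four factors which do not involve $b_1,b_2$. Writing $w_I=\eta^{-|I|}|G_{(I)}|/|G|$, we get
\begin{equation}\label{ratio}
 \frac{\E W^2}{(\E W)^2}\leq\sum_{\substack{I\subseteq\{u,a\}\\J\subseteq\{v,a\}}}w_Iw_J\,
 \E\bigl[(1+\eta^{-1}\1_{xb_1=b_2})(1+\eta^{-1}\1_{yb_1=b_2})\bigr],
\end{equation}
where now $x\in G_{(I)}$, $y\in G_{(J)}$ and $b_1,b_2\in B$ are independent and uniform.

For $|I|=0,1,2$ the weight $w_I$ equals $1$, $n^{-1/3}$ and $n^{1/3}/|G_ua|$ respectively. Thus $w_I\leq200$, and likewise $w_J\leq200$. The expectation in \eqref{ratio} is at most
\[
 1+\frac2{\eta|B|}+\frac{\E\fix(y^{-1}x)}{(\eta|B|)^2}.
\]
Here $\eta|B|\geq n^{1/3}/5$. Separating the case $x=y$ and using (ii), we have
\[
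 \E\fix(y^{-1}x)\leq n^{2/3}+n\,\frac{|G_{(I\cup J)}|}{|G_{(I)}||G_{(J)}|}.
\]
So each of the sixteen terms of \eqref{ratio} is $\O(1+T_{I,J})$, where
\[
 T_{I,J}=n^{1/3}\,n^{2(|I|+|J|)/3}\,|G_{(I\cup J)}|/|G|^2.
\]
It remains to check, using (i), that $T_{I,J}\leq1$.
\begin{itemize}
\item If $|I|+|J|=4$, then $G_{(I\cup J)}=G_{uva}=1$, so $T_{I,J}=n^3/|G|^2\leq1$.
\item If $|I|+|J|=3$, then $|I\cup J|\geq2$, so $T_{I,J}\leq n^{8/3}/|G|^2\leq1$ by (iii).
\item If $|I|+|J|\in\{1,2\}$, then $|G_{(I\cup J)}|\leq|G|/n$, so $T_{I,J}\leq n^{2/3}/|G|\leq1$.
\item If $I=J=\emptyset$, then $T_{I,J}=n^{1/3}/|G|\leq1$.\qedhere
\end{itemize}
\end{proof}

\begin{proof}[Proof of Proposition~\ref{complex}]
Let $S_1,S_2,\dots$ be independent copies of $S$. Fix $u\neq v$ and let $A$ be the set of admissible points. Call $a,b\in A$ \emph{$j$-equivalent} if the paths $(u,a,v)$ and $(u,b,v)$ are homotopic, with fixed ends, in $\Sigma(\{S_1,\dots,S_j\})$. This holds in particular if $\{u,a,b\}$ and $\{v,a,b\}$ are triangles, since both paths are then homotopic to $(u,a,b,v)$. Let $Y_j=0$ if some class has more than $3n/4$ points, and otherwise let $Y_j$ be the number of classes.

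Condition on $S_1,\dots,S_j$ and suppose that $Y_j>0$. For each class, apply Lemma~\ref{moment} to one of its points and to its complement in $A$, which has size at least $n/5$. With probability at least $c$ the class merges with another one when $S_{j+1}$ is added. If $t$ classes take part in mergers, then the number of classes drops by at least $t/2$. Hence
\[
 \E Y_{j+1}\leq(1-c/2)\E Y_j,
\]
and $\E Y_k\leq n^{-3}$ for a suitable $k\ll\log n$ independent of $(u,v)$. Moreover $\E|S|^2\ll n^{2/3}$. By Markov's inequality and a union bound we can fix $S_1,\dots,S_k$ such that $\sum_j|S_j|^2\ll n^{2/3}\log n$ and every pair $u\neq v$ has a $k$-equivalence class of more than $3n/4$ points.

From each of the at most $2n^{2/3}$ orbits of $G$ on pairs $u\neq v$ choose one pair $(u,v)$, and choose a point $a$ in its large class. Let $\cS$ consist of $S_1,\dots,S_k$ and these sets $\{u,v,a\}$. The complex $\Sigma(\cS)$ is $G$-invariant. So for every pair $u\neq v$ there are more than $3n/4$ points $b$ such that the edge $(u,v)$ is homotopic to $(u,b,v)$.

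Given distinct $u,v,w$, some point $b$ has this property for all three of $(u,v)$, $(v,w)$ and $(w,u)$. The loop $(u,v,w,u)$ is then homotopic to $(u,b,v,b,w,b,u)$, which is null-homotopic. As the $1$-skeleton is complete, $\Sigma(\cS)$ is simply connected.
\end{proof}

\section{Counting simple groups}

In the next two results $H$ is a fixed finite group, and $n\geq2$ and $L$ are integers with $n|H|\leq2^L$. First we turn a simply connected complex into a presentation.

\begin{lem}\label{presentation}
Let $M\geq1$. Consider the transitive groups $G$ of degree $n$ and rank at most $M$, with point stabilizer isomorphic to $H$, for which $\Sigma(\cS)$ is simply connected for some family $\cS$ with $\sum_{S\in\cS}|S|^2\leq M$. These groups fall into at most $2^{\O(ML^2)}$ isomorphism types.
\end{lem}
\begin{proof}
Identify $H$ with a point stabilizer $G_\alpha$. Let $t_1,\dots,t_r$ represent the double cosets of $H$ in $G$ other than $H$, so that $r<\min(M,n)$. We may assume that the members of $\cS$ are nonempty. For $a\in S\in\cS$ choose $g_{S,a}\in G$ with $g_{S,a}\alpha=a$. Record the following relations, which hold in $G$:
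\begin{enumerate}
\item[(R1)] $t_iyt_i^{-1}=\phi_{t_i}(y)$, for each $i$ and all $y$ in the domain of $\phi_{t_i}$;
\item[(R2)] for each $i$, one relation $t_i^{-1}=ht_jh'$ with $h,h'\in H$;
\item[(R3)] for each $S\in\cS$ and each pair of distinct $a,b\in S$, one relation $g_{S,a}^{-1}g_{S,b}=ht_jh'$ with $h,h'\in H$.
\end{enumerate}
Let $\tilde G$ be the group generated by $H$ and by symbols $t_i$ and $g_{S,a}$, subject to these relations. The presentation is specified by $r$, the sizes of the sets $S$, a list of $r$ partial automorphisms of $H$, and at most $2M$ triples $(h,j,h')$. By Lemma~\ref{extensions}(a) there are $2^{\O(ML^2)}$ possibilities. It therefore suffices to show that the subgroup $G_1=\langle H,t_1,\dots,t_r\rangle$ of $\tilde G$ is isomorphic to $G$.

The natural homomorphism $\tilde G\to G$ is injective on $H$ and maps $G_1$ onto $G$. It induces a map $\tilde G/H\to\Omega$, and its kernel is transitive on each fibre. Join $xH$ to $yH$ if $x^{-1}y\in\bigcup_iHt_iH$. By (R2) this defines an undirected graph on $\tilde G/H$, which is $\tilde G$-invariant. By (R1) the $H$-orbit of the vertex $t_iH$ maps bijectively onto $Ht_i\alpha$. So the neighbours of the vertex $H$ map bijectively onto $\Omega\setminus\{\alpha\}$, and the graph is a covering of the complete graph on $\Omega$.

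By (R3) each $S\in\cS$ lifts to the clique $\{g_{S,a}H:a\in S\}$. Translating by $\tilde G$, we see that every lift of the boundary of a triangle of $\Sigma(\cS)$ is a closed path. The covering thus extends to a covering of $\Sigma(\cS)$. By simple connectivity each component maps bijectively onto $\Omega$. The component of the vertex $H$ is $G_1/H$, so $|G_1|=n|H|=|G|$, as required.
\end{proof}

\begin{prop}\label{relative}
Suppose that $|H|\geq\sqrt n$. Up to isomorphism, at most $2^{\O(n^{2/3}L^5)}$ nonabelian simple groups $G$ have a maximal subgroup of index $n$ isomorphic to $H$.
\end{prop}
\begin{proof}
Since $G$ embeds in $S_n$, we may assume that $n$ is large. Let $G$ act on $\Omega=G/H$, with $H=G_\alpha$. Condition (i) of the previous section holds. We count the groups in three cases.

\textit{Case 1: condition} (ii) \textit{fails.}
Let $x\neq1$ have more than $n^{2/3}$ fixed points, and let $X$ be its conjugacy class. Put $k=\lceil Ln^{1/3}\rceil$. A given element of $X$ fixes none of $k$ independent random points with probability at most $e^{-L}$. As $|X|\leq2^L$, there are $g_1,\dots,g_k\in G$ with
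\[
 X\subseteq U:=\bigcup_{i=1}^kg_iHg_i^{-1}.
\]
For $y\in H$ let the pair $(i,y)$ represent $g_iyg_i^{-1}\in U$. Let $z_1,\dots,z_L$ generate $G$, and put $z_0=1$. Record a pair representing $x$, together with the partial automorphisms
\[
 \phi_{g_j^{-1}z_eg_i}\qquad(1\leq i,j\leq k,\ 0\leq e\leq L).
\]
There are $2^{\O(k^2L^3)}=2^{\O(n^{2/3}L^5)}$ possible records.

Conjugation by $z_e$ takes the element represented by $(i,y)$ to the element represented by $(j,y')$ if and only if $\phi_{g_j^{-1}z_eg_i}(y)=y'$. With $e=0$, the record determines $U$ as a quotient set of $\{1,\dots,k\}\times H$. It then determines the partial maps on $U$ given by conjugation by $z_1,\dots,z_L$. The class $X$ is the smallest subset of $U$ which contains $x$ and is closed under these maps. Their restrictions to $X$ generate a group isomorphic to $G$, so the record determines $G$.

\textit{Case 2: condition} (ii) \textit{holds and} (iii) \textit{fails.}
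Choose $\beta\neq\alpha$ such that $K=G_{\alpha\beta}$ has order greater than $n^{1/3}/100$. By \eqref{orbits}, both $H$ and $K$ have $\O(n^{2/3})$ orbits. Each orbit of $H$ is determined up to isomorphism by a subgroup of $H$, so there are $2^{\O(n^{2/3}L^2)}$ possibilities for the $H$-set $\Omega$. Fix one of them.

Take $g\in G$ with $g\beta=\alpha$. Then $G=\langle H,g\rangle$ by maximality, and $\phi_g$ has domain $K$. Since $g(y\omega)=\phi_g(y)g\omega$ for $y\in K$, the permutation $g$ is determined by $\phi_g$ and the image of one point from each $K$-orbit. This leaves at most $2^{2L^2}n^{\O(n^{2/3})}$ possibilities for $g$.

\textit{Case 3: conditions} (ii) \textit{and} (iii) \textit{hold.}
The rank is at most $2n^{2/3}$. By Proposition~\ref{complex} we can apply Lemma~\ref{presentation} with $M\ll n^{2/3}L$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{count}(a)]
By Proposition~\ref{order} there is an integer $L$ with $\ell^9\leq L\ll\ell^9$ such that every simple subgroup of $S_n$ is alternating or has order at most $2^L$. Let $b(N)$ be the number of isomorphism types of simple subgroups of $S_n$ of order $N$. Put $D=C_0n^{2/3}L^5$, where $C_0$ is a large constant. We prove by induction on $N$ that
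\[
 b(N)\leq N^D\qquad(2\leq N\leq2^L).
\]

This is clear if $N$ is prime. Otherwise let $G\leq S_n$ be simple of order $N$, and let $H$ be a proper subgroup of least index $n'$. Then $n'\leq n$, and $|H|\geq\sqrt{n'}$ by Lemma~\ref{BF}. There are at most $2^{L^2}$ possibilities for the sequence $N_1,\dots,N_k$ of orders of the composition factors of $H$, and this sequence determines $n'$. By Lemma~\ref{sections} and induction, the factors themselves can be chosen in at most $\prod_iN_i^D\leq(N/2)^D$ ways. Lemma~\ref{extensions}(b) and Proposition~\ref{relative} now give
\[
 b(N)\leq2^{L^2}\,(N/2)^D\,2^{2L^4}\,2^{\O(n^{2/3}L^5)}\leq N^D,
\]
provided that $C_0$ is large enough. Consequently $s(n)\leq n+2^{L(D+1)}$, and
\[
 \log s(n)\ll n^{2/3}(\log n)^{54}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{order-N}]
By Lemma~\ref{BF}, a nonabelian simple group of order at most $N$ embeds in $S_n$ for $n=\lfloor N^{2/3}\rfloor$. A group of order $N$ has at most $\log_2N$ composition factors, with at most $N+s(n)$ possibilities for each. The result follows from Theorem~\ref{count}(a) and Lemma~\ref{extensions}(b).
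\end{proof}

\section{Two permutations}\label{two}

It remains to pass from simple groups to primitive groups. We keep the integer $L$ from the proof of Theorem~\ref{count}(a), and we call a quantity \emph{quasipolynomial} if it is at most $\exp((\log n)^{\O(1)})$.

\begin{proof}[Proof of Theorem~\ref{count}(b)]
Let $G\leq S_n$ be primitive and let $M$ be a minimal normal subgroup of $G$. Then $M$ is transitive and $M\cong T^k$, where $T$ is a simple subgroup of $S_n$.

First we show that $k\leq2\ell$. Choose a minimal family of the $k$ factors whose product is transitive. By minimality each factor in turn strictly enlarges the orbits of the partial product, and by normality it at least doubles their size. So the family has at most $\ell$ members. The product of the other factors centralizes a transitive group, so it is semiregular and has at most $\ell$ factors as well.

Next we show that, given $T$ and $k$, the number of subgroups $U$ of index $n$ in $T^k$ is quasipolynomial. If $|T|\leq2^L$, this follows from Lemma~\ref{extensions}(a). Otherwise $T=A_m$ with $\ell^8\leq m\leq n$. The group $U$ meets each factor in a subgroup of index at most $n$. By Lemma~\ref{small-index} it therefore contains a product $V=\prod_{i=1}^k\Alt(\Delta_i)$ with $|\Delta_i|=m-\ell-2$. Both the number of choices for $V$ and the index $|T^k:V|$ are at most $R:=n^{k(\ell+2)}$. Since $U$ is generated by $V$ and at most $\log_2R$ cosets of $V$, the assertion follows. Hence the number of possibilities for $M$, up to conjugacy in $S_n$, is at most $s(n)$ times a quasipolynomial factor.

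Finally, $G/M$ is a subgroup of $N_{S_n}(M)/M$. This quotient has order at most $n|\Out(M)|$, because the centralizer of $M$ is semiregular. We have $|\Out(M)|\leq2^{(kL)^2}$ if $|T|\leq2^L$, and $|\Out(M)|=2^kk!$ otherwise. By Lemma~\ref{extensions}(a) the number of groups $G$ belonging to a given $M$ is quasipolynomial. Altogether there are at most
\begin{equation}\label{classes}
 s(n)\exp\bigl((\log n)^{\O(1)}\bigr)
\end{equation}
conjugacy classes of primitive subgroups, and (b) follows from (a).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $H$ run through representatives of the conjugacy classes of primitive subgroups of $S_n$ not containing $A_n$. Each $H$ has at most $n!/|H|$ conjugates. By \eqref{classes} and Lemma~\ref{classical}(c),
\begin{equation}\label{final}
 P_2(n)\leq\sum_H\frac{n!}{|H|}\cdot\frac{|H|^2}{n!^2}=\frac1{n!}\sum_H|H|\leq\frac{s(n)\exp\bigl(\O(\sqrt n(\log n)^2)\bigr)}{n!}.
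\end{equation}
The theorem follows from Theorem~\ref{count}(a).
\end{proof}

We close with the lower bound mentioned in the introduction. Let $n=\binom m2$ with $m\geq7$, and let $S_m$ act on $2$-subsets. This primitive group is the normalizer of $A_m$ in $S_n$, so it has $n!/m!$ conjugates. Each conjugate contains $p(S_m)\,m!^2$ pairs which generate it or its subgroup of index $2$, and such a pair determines the conjugate. Since $p(S_m)\to1$, we obtain for these $n$
\[
 P_2(n)\geq\frac{p(S_m)\,m!}{n!}=\frac{\exp\bigl((2^{-1/2}+o(1))\sqrt n\log n\bigr)}{n!}.
\]
By \eqref{final}, the optimal exponent $1/2$ would follow from a CFSG-free proof that $s(n)\leq\exp(n^{1/2+o(1)})$. We leave this open.

\end{document}
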